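\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\W}{\mathcal W}
\newcommand{\PP}{\mathbf P}
\newcommand{\ci}{\tilde\chi}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks

\title{Mixed-norm estimates beyond the Lacey--Thiele range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Benea and Muscalu proved mixed-norm and multiple vector-valued estimates for
multilinear multipliers singular along a subspace. Their range is described by
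parameters $\alpha_j<\frac12$. We remove this restriction for all rank-one
operators given by a Calder\'on--Zygmund kernel, in every dimension and for any
number of functions. In particular, the bilinear Hilbert transform maps
$L^{p_1}\times L^{p_2}$ into $L^p$ whenever $1<p_1,p_2\le\infty$ and
$\frac1p=\frac1{p_1}+\frac1{p_2}\in(0,2)$, with no need for $p>\frac23$. The proof
combines time-frequency analysis with almost periodicity and a sifting argument
from additive combinatorics.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the range of exponents in the mixed-norm theorem of
Benea and Muscalu \cite{BM}. That theorem is deduced from a local estimate, and its
range is exactly the one which the local estimate allows. For the bilinear Hilbert
transform it contains the restriction $p>\frac23$ of Lacey and Thiele
\cite{LT1,LT2}. We prove a stronger local estimate, in which this restriction
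disappears.

We begin with the setting. Let $n\ge2$ and $d\ge1$, and let $\Gamma\subset\R^{dn}$
be a subspace of dimension $d$ which is non-degenerate: the space
\[
\tilde\Gamma=\{(\xi_1,\dots,\xi_{n+1}):(\xi_1,\dots,\xi_n)\in\Gamma,\
\xi_1+\dots+\xi_{n+1}=0\}
\]
is a graph over each of the variables $\xi_j\in\R^d$. If
$|\partial^\beta m(\xi)|\lesssim\dist(\xi,\Gamma)^{-|\beta|}$ for sufficiently many
$\beta$, then
\[
T_m(f_1,\dots,f_n)(x)=\int_{\R^{dn}}m(\xi)\prod_{j=1}^n\hat f_j(\xi_j)
e^{2\pi ix\cdot\xi_j}\,d\xi
\]
is an operator of \emph{rank one}. We call it a \emph{kernel operator} if $m$ is
invariant under translations along $\Gamma$. It then has the form
\[
T_m(f_1,\dots,f_n)(x)=\int_{\Gamma^\perp}f_1(x+t_1)\cdots f_n(x+t_n)K(t)\,dt
\]
with a Calder\'on--Zygmund kernel $K$. This is the kernel representation used in
\cite{BM}, and it includes the bilinear Hilbert transforms on $\R^d$.

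\begin{definition}
A \emph{H\"older tuple} is a tuple $(p_1,\dots,p_{n+1})$ with $\sum_j1/p_j=1$,
$1<p_1,\dots,p_n\le\infty$ and $0<p_{n+1}'<\infty$. The number $1/p_{n+1}$ may be
negative. The tuple is \emph{$(a_1,\dots,a_{n+1})$-local} if $1/p_j<a_j$ for every
$j$.
\end{definition}

For a vector index $P=(p^1,\dots,p^d)$ we write
$L^P_{\R^d}=L^{p^1}_{x_1}\cdots L^{p^d}_{x_d}$, the norm in $x_d$ being taken first.
The spaces $L^R_{\mathcal X}$ over a finite, possibly empty, product $\mathcal X$
of $\sigma$-finite measure spaces are defined in the same way. Conditions on vector
indices are read componentwise. Estimates are understood a priori, for bounded
measurable functions with compact support in $x$. In rank one, the main result of
\cite{BM} is the following.

\begin{theorem}[Benea--Muscalu]\label{thm:BM}
Let $T$ have rank one, and let $\alpha_1,\dots,\alpha_{n+1}\in(0,\frac12)$ have sum
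$1$. If $(P_1,\dots,P_{n+1})$ and $(R_1,\dots,R_{n+1})$ are
$(1-\alpha_1,\dots,1-\alpha_{n+1})$-local H\"older tuples, then
\begin{equation}\label{eq:main}
\|T(f_1,\dots,f_n)\|_{L^{P_{n+1}'}_{\R^d}L^{R_{n+1}'}_{\mathcal X}}
\lesssim\prod_{j=1}^n\|f_j\|_{L^{P_j}_{\R^d}L^{R_j}_{\mathcal X}}.
\end{equation}
\end{theorem}

Our main theorem replaces the interval $(0,\frac12)$ by $(0,1)$.

\begin{theorem}\label{thm:main}
Let $T$ be a kernel operator of rank one, and let
$\alpha_1,\dots,\alpha_{n+1}\in(0,1)$ have sum $1$. If $(P_1,\dots,P_{n+1})$ and
$(R_1,\dots,R_{n+1})$ are $(1-\alpha_1,\dots,1-\alpha_{n+1})$-local H\"older tuples,
then \eqref{eq:main} holds. It also holds when the norms in the spatial variables
and in the variables of $\mathcal X$ are interlaced in any order, the same for all
the functions.
\end{theorem}

To compare the two ranges, let $u_j$ be the largest reciprocal of a component of
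$P_j$ or $R_j$. Theorem \ref{thm:BM} requires $\sum_j\max(u_j,\frac12)<n$, whereas
Theorem \ref{thm:main} requires
\begin{equation}\label{eq:range}
\sum_{j=1}^{n+1}\max(u_j,0)<n.
\end{equation}
A single H\"older tuple always satisfies \eqref{eq:range}. So the result is new
even for scalar functions and ordinary Lebesgue norms.

\begin{corollary}\label{cor:BHT}
Kernel operators of rank one map $L^{p_1}(\R^d)\times\dots\times L^{p_n}(\R^d)$ into
$L^{p_{n+1}'}(\R^d)$ for every H\"older tuple. In particular,
\[
\Big\|\,\mathrm{p.v.}\!\int_\R f(x+t)g(x-t)\frac{dt}t\Big\|_p\lesssim
\|f\|_{p_1}\|g\|_{p_2},\qquad 1<p_1,p_2\le\infty,\quad
\frac1p=\frac1{p_1}+\frac1{p_2}>0 .
\]
\end{corollary}

Theorem \ref{thm:main} comes from a bound by a maximal function. Put
$\av f{s,Q}=(|Q|^{-1}\int_Q|f|^s)^{1/s}$ and
$\mathcal M_{\vec s}(\vec f)(x)=\sup_{Q\ni x}\prod_{j=1}^{n+1}\av{f_j}{s_j,Q}$, the
supremum being over cubes.

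\begin{theorem}\label{thm:sparse}
If $T$ is a kernel operator of rank one, $1<s_1,\dots,s_{n+1}<\infty$ and
$\sum_j1/s_j<n$, then
\[
\Big|\int T(f_1,\dots,f_n)f_{n+1}\Big|\lesssim\int\mathcal M_{\vec s}(\vec f).
\]
\end{theorem}

Let us place these statements in context. Scalar bounds for general symbols are due
to Muscalu, Tao and Thiele \cite{MTT}. Sparse bounds were obtained under the
condition $\sum_j\max(1/s_j,\frac12)<n$ in \cite{CDO,BMs,BM}, and extrapolation
\cite{Ni,LMMOV} turns such bounds into vector-valued and mixed-norm estimates.
Recently Di Plinio \cite{DP} and Hu \cite{Hu1} reached the weak-type bound on the
line $p=\frac23$. Alves and Grafakos \cite{AG} disproved the restricted weak type
$(1,1,\frac12)$, and they record the range $\frac12<p\le\frac23$ as open. The recent
bounds for the trilinear Hilbert transform \cite{OAI,Hu2} concern an operator of
rank two and are not used here.

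The restriction to kernel operators cannot simply be dropped. For $n=2$ and $d=1$,
no bound with $p<\frac23$ holds uniformly over all symbols of rank one
\cite{La,CDO,DP}. We make no claim about operators of higher rank, which \cite{BM}
also treats. Some condition linking the different components is needed as well. In
Section \ref{sec:app} we show that the constant in \eqref{eq:range} cannot be
increased when $n=2$, and we answer negatively the question in \cite{BM} of whether
each component may have its own parameters $\alpha_j$.

The proof has three parts. First, time-frequency analysis controls the operator by
the $\ell^{2n}$ norms of local Fourier coefficients. These norms are too large for
a function which concentrates on Bohr sets, and this is the source of the old
restriction. Second, such concentration is the only obstruction. If the functions
are spread out relative to Bohr sets of low complexity, we can cut them along
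translates of one Bohr set and recover the bound which is natural at a single
scale. This step uses the linear relation satisfied by the points $x+t_j$ and $x$.
Third, a stopping time reduces general functions to functions of this kind.

Several ingredients are borrowed. Trees and sizes come from \cite{LT1,MTT}, and the
scheme of localizing first from \cite{BMs,BM}. Splitting a function on stopping
cubes according to its frequencies is in the spirit of \cite{NOT}. Good cubes come
from \cite{NTV,Hy}. Lemma \ref{lem:CS} is the almost periodicity argument of Croot
and Sisask \cite{CS} and Sanders \cite{Sa}, with Chang's lemma \cite{Ch}. Its
combination with sifting in Proposition \ref{prop:inverse}, and the use of density
increments to reach spread functions, follow Kelley and Meka \cite{KM}; see also
\cite{BS}. Pigeonholing the radius of a Bohr set goes back to Bourgain \cite{Bo}.
We prove the versions that we need. Apart from classical facts, only the weighted
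theory in Theorem \ref{thm:extrap} is quoted.

Section \ref{sec:T} contains the time-frequency analysis, and Section
\ref{sec:flat} the estimate for spread functions, which we call flat. The local
estimate is proved in Section \ref{sec:local}. Theorems \ref{thm:sparse} and
\ref{thm:main} are deduced in Section \ref{sec:mixed}, and Section \ref{sec:app}
examines the case of two exponents.

\section{A study of the operator $T$}\label{sec:T}

Lengths and distances in $\R^d$ are taken in the supremum norm. A cube $Q$ has
center $c_Q$ and sidelength $\ell(Q)$, and its $i$th dyadic ancestor is $Q^{(i)}$.
We write $\av fQ$ for the mean of $f$ on $Q$, $e(t)=e^{2\pi it}$,
$\tilde f(x)=f(-x)$ and $\ci_Q(x)=(1+\dist(x,Q)/\ell(Q))^{-1}$. The integer
$\mathsf N$ is large in terms of $n$ and $d$. Implicit constants may depend on $T$.

\subsection{Localization and discretization}
By non-degeneracy,
$\tilde\Gamma=\{(B_1^T\eta,\dots,B_{n+1}^T\eta):\eta\in\R^d\}$, where the matrices
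$B_j$ are invertible and have sum zero. Multiplying them by a constant, we arrange
that $|B_jx|\le\epsilon_0|x|$ with $\epsilon_0=1/(100n)$. Fix
$0<\epsilon_1\le\epsilon_0$ so that each $B_j([-\frac12,\frac12)^d)$ contains
$[-2\epsilon_1,2\epsilon_1]^d$. Let
\[
V=\Big\{(x_1,\dots,x_{n+1}):\sum_jB_jx_j=0\Big\}.
\]
Any $n$ of the variables $x_j$ form a system of coordinates on $V$.

A Littlewood--Paley decomposition on $\Gamma^\perp$ gives
$m=\sum_{\ell\in2^\Z}m_\ell$, where $m_\ell$ is constant along $\Gamma$ and is
supported where $\dist(\xi,\Gamma)\sim C_0/\ell$. The large constant $C_0$ is chosen
below. Take a Schwartz function $\chi$ with $\hat\chi(0)=1$ and with $\hat\chi$
supported in $(-1,1)^d$. The functions $\chi_Q(x)=\chi((x-c_Q)/\ell(Q))$ add up to
$1$ over each generation of a dyadic grid. Define
\[
\Lambda_Q(\vec f)=\int\chi_Q\,T_{m_{\ell(Q)}}(f_1,\dots,f_n)\,f_{n+1}.
\]
Since $T$ is a kernel operator,
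\begin{equation}\label{eq:kernel}
\Lambda_Q(\vec f)=\int_VK_Q(\vec x)\prod_jf_j(x_j)\,d\vec x,\qquad
|K_Q(\vec x)|\lesssim|Q|^{1-n}\prod_j\ci_Q(x_j)^{\mathsf N}.
\end{equation}

A \emph{multi-tile} $P$ consists of a dyadic cube $Q_P$, of sidelength $\ell_P$, and
points $c_P^1,\dots,c_P^{n+1}\in\ell_P^{-1}\Z^d$ such that
\begin{itemize}
\item[(a)] $|c_P^i-c_P^j|\le C_1/\ell_P$ for all $i,j$, where $C_1\ge20$ is fixed;
\item[(b)] for each $\xi\in\R^d$, at least two indices $j$ satisfy
$|\xi-c_P^j|\ge20/\ell_P$.
\end{itemize}
A \emph{wave packet} $\phi_P^j$ has Fourier support in
$B_j^T\{\eta:|\eta-c_P^j|\le2/\ell_P\}$, and
\[
\big|\partial^\beta\big(e(-B_j^Tc_P^j\cdot x)\phi_P^j(x)\big)\big|\lesssim
\ell_P^{-|\beta|}|Q_P|^{-1}\ci_{Q_P}(x)^{\mathsf N},\qquad|\beta|\le\mathsf N.
\]

\begin{lemma}\label{lem:model}
For suitable $C_0,C_1$ there are wave packets $\phi^j_{P,\mu}$,
$\mu\in\Z^{d(n+1)}$, with uniform constants, such that
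\begin{equation}\label{eq:model}
|\Lambda_Q(\vec f)|\le\sum_\mu(1+|\mu|)^{-d(n+1)-1}\sum_{P:\,Q_P=Q}|Q|
\prod_{j=1}^{n+1}|\langle f_j,\phi^j_{P,\mu}\rangle|.
\end{equation}
\end{lemma}

\begin{proof}
Let $\ell=\ell(Q)$. In the variables $\xi_j=B_j^T\eta_j$, the symbol of $\Lambda_Q$
is $|Q|e(c_Q\cdot\sum\xi_j)$ times the function
$\hat\chi(-\ell\sum\xi_j)m_\ell(\xi_1,\dots,\xi_n)$, which is smooth at scale
$1/\ell$. On its support $|\eta_i-\eta_j|\lesssim C_0/\ell$. Suppose that, at a
point of the support, all but one of the $\eta_j$ lie within $21/\ell$ of some
$\xi$. As $|\sum B_j^T\eta_j|\le1/\ell$ and $\sum B_j=0$, the remaining one lies
within $O(1/\ell)$ of $\xi$. The distance to $\Gamma$ is then $O(1/\ell)$, which is
impossible for large $C_0$.

Insert in each $\eta_j$ a smooth partition of unity subordinate to the cubes
$|\eta_j-c|\le1/\ell$, $c\in\ell^{-1}\Z^d$. The nonzero pieces correspond to
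multi-tiles. Expand each piece in a Fourier series on the doubled cube. The
coefficients decay rapidly in $\mu$. The $\mu$th term is a tensor product of wave
packets, with constants polynomial in $\mu$, and part of the decay absorbs these
constants.
\end{proof}

From now on only \eqref{eq:kernel} and \eqref{eq:model} are used. Both are symmetric
in the $n+1$ functions. When using \eqref{eq:model} we fix $\mu$, omit it from the
notation, and consider finite sets of multi-tiles.

A dyadic cube is \emph{good} if
$\dist(Q,\R^d\setminus Q^{(i)})\ge2^{i/2}\ell(Q)$ for all $i\ge i_0$. We use the
standard random grids, in which a cube of sidelength $\ell$ is translated by
$\sum_{2^i<\ell}2^i\varpi_i$, with independent uniform $\varpi_i\in\{0,1\}^d$. For
large $i_0$, every cube is good with the same probability $\pi_0>0$. Goodness
depends only on the $\varpi_i$ with $2^i\ge\ell$, so it is independent of the
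position. Hence, for Schwartz functions,
\begin{equation}\label{eq:random}
\int T(f_1,\dots,f_n)f_{n+1}=\pi_0^{-1}\lim_{k\to\infty}\E
\sum_{Q\text{ good},\ |\log_2\ell(Q)|\le k}\Lambda_Q(\vec f).
\end{equation}
Fix $J$ with $2^J\ge2C_1$. Fix also a grid and a finite set of good cubes for which
$\log_2\ell(Q)$ is constant modulo $J$. We call these cubes \emph{active}. We let
$\Lambda_S$ be the sum of $\Lambda_Q$ over the active cubes in a set $S$, and we
keep only the multi-tiles with active $Q_P$. No constant will depend on these
choices.

\begin{definition}
A \emph{region} is a finite set $S$ of dyadic cubes with a largest element $Q_S$,
its \emph{top}, which contains every dyadic cube between one of its members and
$Q_S$. Its \emph{leaves} are the maximal dyadic subcubes of $Q_S$ not in $S$; they
partition $Q_S$. We put $[f]_S=\max_{Q\in S}\av{|f|}Q$. A family of pairwise
disjoint regions is \emph{$N$-Carleson} if
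$\sum_{Q_{S}\subset X}|Q_{S}|\le N|X|$ for every dyadic cube $X$.
\end{definition}

Among pairwise disjoint regions, at most one has a cube inside $X$ without having
its top inside $X$, because such a region contains $X$. It follows that if each
member of an $N$-Carleson family is partitioned into an $N'$-Carleson family, the
result is $N'(N+1)$-Carleson.

\begin{lemma}[Tails]\label{lem:tails}
Let $1\le s_j\le\infty$ with $\sum_j1/s_j\le n$, and put
$\tau(R)=\sup_{i\ge0}\prod_j\av{f_j}{s_j,R^{(i)}}$. Then
$|\Lambda_Q(\vec f)|\lesssim|Q|\tau(Q)$ for active $Q$. If $S$ consists of cubes
contained in a dyadic cube $R$, then replacing any of the $f_j$ by $f_j\one_R$
changes $\Lambda_S(\vec f)$ by $O(|R|\tau(R))$.
\end{lemma}

\begin{proof}
For a cube $X$ we have
$\int_{V\cap X^{n+1}}\prod|f_j(x_j)|\lesssim|X|^n\prod\av{f_j}{s_j,X}$. This is a
change of variables for $\vec s=(1,\dots,1,\infty)$ and its permutations, and
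H\"older's inequality gives the other cases. By goodness and \eqref{eq:kernel}, the
points $\vec x$ for which $Q^{(i)}$ is the first ancestor containing every $x_j$
contribute $O(2^{-i}|Q|\prod\av{f_j}{s_j,Q^{(i)}})$ to $\Lambda_Q$. Summing in $i$
proves the first claim. For the second, only the $Q^{(i)}\supsetneq R$ matter. So
$\Lambda_Q$ changes by $O(|Q|\tau(R)\ell(Q)/\ell(R))$, and this sums to
$O(|R|\tau(R))$.
\end{proof}

\subsection{Trees and sizes}
For a dyadic cube $R$ and $\xi\in\R^d$, the \emph{tree} $\mathbf T(R,\xi)$ consists
of the multi-tiles with $Q_P\subset R$ and $|\xi-c_P^1|\le2C_1/\ell_P$. It has
$O(1)$ members over each cube. A member is \emph{$j$-lacunary} if
$|\xi-c_P^j|\ge20/\ell_P$. For a sequence $(a_P)_{P\in\PP}$, let
\[
\size_j(a;\PP)=\sup_{R,\xi}\Big(\frac1{|R|}
\sum_{P\in\PP\cap\mathbf T(R,\xi),\ j\text{-lacunary}}|Q_P||a_P|^2\Big)^{1/2}.
\]
We write $\size_j(f;\PP)$ when $a_P=\langle f,\phi_P^j\rangle$. The size dominates
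every $|a_P|$. Thus (b) and the Cauchy--Schwarz inequality give the tree estimate
\begin{equation}\label{eq:tree}
\sum_{P\in\PP\cap\mathbf T(R,\xi)}|Q_P|\prod_j|a_P^j|\lesssim
|R|\prod_j\size_j(a^j;\PP).
\end{equation}
The next lemma is standard \cite{LT1,MTT,BM}. We include its proof because
conventions vary.

\begin{lemma}[Decomposition]\label{lem:decomp}
If $\size_j(f;\PP)\le2\lambda$, one can remove from $\PP$ trees $\mathbf T(R,\xi)$
with $\sum|R|\lesssim\lambda^{-2}\|f\|_2^2$ so that the remaining size is at most
$\lambda$.
\end{lemma}

\begin{proof}
Write $a_P=\langle f,\phi_P^j\rangle$ and $c_P=c_P^j$. A lacunary member has
$\pm(\xi-c_P)_i\ge20/\ell_P$ for some sign and some coordinate. We treat these $2d$
cases in turn, and describe the first. Let $\mathbf T^+$ consist of the remaining
members of $\mathbf T(R,\xi)$ with $(\xi-c_P)_1\ge20/\ell_P$. As long as there are
trees with $\sum_{\mathbf T^+}|Q_P||a_P|^2\ge\lambda^2|R|/(2d)$, choose one with
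$\xi_1$ minimal and remove the whole tree.

Let $P\in\mathbf T^+$ and $P'\in\mathbf T'^+$ belong to selected trees with tops
$(R,\xi)$ and $(R',\xi')$. We claim that
\begin{equation}\label{eq:disjoint}
\ell_{P'}<\ell_P,\quad|c_P-c_{P'}|\le8/\ell_{P'}\quad\Longrightarrow\quad
Q_{P'}\cap R=\emptyset.
\end{equation}
Indeed, separation of scales gives $|\xi-c_{P'}|\le10/\ell_{P'}$. Hence
$\xi_1<\xi_1'$, and $\mathbf T$ was selected first. If $Q_{P'}$ met $R$, then $P'$
would have been removed with $\mathbf T$.

Let $\Sigma$ be the sum of $|Q_P||a_P|^2$ over all the sets $\mathbf T^+$, so that
$\lambda^2\sum|R|\lesssim\Sigma$. We have
$\Sigma\le\|f\|_2\|\sum|Q_P|a_P\phi_P^j\|_2$. Expand the square of the last norm.
Pairs of equal scale contribute $O(\Sigma)$ by Schur's test. For fixed
$P\in\mathbf T^+$, consider the $P'$ with $\ell_{P'}<\ell_P$ and
$\langle\phi_P^j,\phi_{P'}^j\rangle\ne0$. By \eqref{eq:disjoint}, their cubes avoid
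$R$ and have bounded overlap. The remaining pairs therefore contribute at most a
constant times
\[
\lambda^2\sum_{\mathbf T}\sum_{P\in\mathbf T^+}\int_{\R^d\setminus R}
\ci_{Q_P}^{\,2d+2}\lesssim\lambda^2\sum|R|\lesssim\Sigma.
\]
Thus $\Sigma\lesssim\|f\|_2^2$.
\end{proof}

As a consequence, for every index $i$,
\begin{equation}\label{eq:SE}
\sum_{P\in\PP}|Q_P|\prod_j|\langle f_j,\phi_P^j\rangle|\lesssim
\|f_i\|_2\prod_{j\ne i}\size_j(f_j;\PP)^{1-1/n}\|f_j\|_2^{1/n}.
\end{equation}
To see this, normalize $\|f_j\|_2=1$ and call the sizes $\sigma_j$. Iterating Lemma
\ref{lem:decomp} and using \eqref{eq:tree} bounds the left side by
$\sum_{k\in\Z}2^k\prod_{j\ne i}\min(2^{-k},\sigma_j)$. Split this sum where
$2^{-nk}=\prod_{j\ne i}\sigma_j$.

\begin{lemma}\label{lem:size}
Let $S$ be a region, let $f$ be supported in $Q_S$, and suppose that
$|\widehat{f\one_I}|\le\sigma|I|$ for all leaves $I$. If $Q_P\in S$ for all
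$P\in\PP$, then $\size_j(f;\PP)\lesssim\sigma$. In particular
$\size_j(f;\PP)\lesssim[f]_S$.
\end{lemma}

\begin{proof}
Fix $(R,\xi)$. The hypothesis is invariant under modulation, so we may multiply $f$
and the wave packets by $e(-B_j^T\xi\cdot x)$. The lacunary packets of the tree
become smooth bumps $\psi_P$ of mean zero adapted to $Q_P$. Write $f=g+\sum_Ib_I$,
with $g=\sum_I\av fI\one_I$ and $b_I=(f-\av fI)\one_I$. As $|g|\le\sigma$, the usual
Carleson measure estimate gives
$\sum_P|Q_P||\langle g,\psi_P\rangle|^2\lesssim\sigma^2|R|$.

If $h-\psi_P$ is constant on $I$, then
$|\langle b_I,\psi_P\rangle|\le2\sigma|I|\|\hat h\|_1$. Put $Q=Q_P$. We claim that
\begin{equation}\label{eq:bI}
|\langle b_I,\psi_P\rangle|\lesssim\sigma
\min\Big(\frac{\ell(I)}{\ell(Q)},\frac{\ell(Q)}{\ell(I)}\Big)
\frac1{|Q|}\int_I\ci_Q^{\,2d+2}.
\end{equation}
If $\ell(I)\le\ell(Q)$, take for $h$ the function $\psi_P-\psi_P(c_I)$, cut off
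smoothly to $2I$. If $\ell(I)>\ell(Q)$, cut off $\psi_P$ smoothly to the
$\ell(Q)$-neighborhood of $I$. Then
$\|\hat h\|_1\lesssim(\ell(I)/\ell(Q))^d|Q|^{-1}\sup_I\ci_Q^{\mathsf N}$. Since $I$
does not contain $Q$, goodness gives $\ell(I)/\ell(Q)\lesssim(\sup_I\ci_Q)^{-2}$,
and \eqref{eq:bI} follows again.

With $b=\sum b_I$, \eqref{eq:bI} yields $|\langle b,\psi_P\rangle|\lesssim\sigma$.
Summing first over the cubes of one scale and then over the scales, it also yields
$\sum_P|Q_P||\langle b,\psi_P\rangle|\lesssim\sigma\int\ci_R^{\,d+1}
\lesssim\sigma|R|$. Multiply these two bounds.
\end{proof}

\subsection{Two time-frequency estimates}
For $g\ge0$ let $E(g)=\|\hat g\|_{2n}^{2n}=\|g^{*n}\|_2^2$, and put
\[
\|f\|_{U(Q)}=\big(|Q|^{1-2n}E(|f|\one_Q)\big)^{1/2n}.
\]
This norm is monotone in $|f|$, and $\|1\|_{U(Q)}\sim1$.

\begin{proposition}\label{prop:U}
Let $S$ be a region, $H\ge2$, and let all $f_j$ be supported in $Q_S$. Suppose that
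$|f_j|\le H$ and $\|f_j\|_{U(Q)}\le1$ for $j\le n$ and $Q\in S$. Then
\[
|\Lambda_S(\vec f)|\lesssim(\log H)^{n(d+1)}|Q_S|^{1/2}\|f_{n+1}\|_2.
\]
\end{proposition}

\begin{proof}
Let $f$ be one of $f_1,\dots,f_n$. On each leaf $I$ expand it in a Fourier series
$\sum_\nu c_{I,\nu}e(\nu\cdot x/\ell(I))$. The parent of $I$ lies in $S$, so the
Plancherel--P\'olya inequality gives $\|c_I\|_{\ell^{2n}}\le C$. For $i\ge0$, let
$f^i$ retain on every leaf the coefficients $c_I^i$ with
$C2^{-i-1}<|c_{I,\nu}|\le C2^{-i}$. Then $f=\sum f^i$ in $L^2$, and
\[
\|f^i\|_2\lesssim\min(2^{(n-1)i},H)|Q_S|^{1/2}.
\]
By H\"older's inequality with exponent $p=2n+i$,
\[
\frac{|\widehat{f^i\one_I}(\xi)|}{|I|}\lesssim\sum_\nu|c^i_{I,\nu}|
\prod_{k=1}^d\frac1{1+|\nu_k-\ell(I)\xi_k|}\lesssim p^d\|c^i_I\|_{\ell^p}
\lesssim(1+i)^d2^{-i}.
\]
Lemma \ref{lem:size} now shows that
$\sum_i\size(f^i)^{1-1/n}\|f^i\|_2^{1/n}\lesssim(\log H)^{d+1}|Q_S|^{1/2n}$. Apply
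\eqref{eq:SE}.
\end{proof}

The second estimate will end our recursion. It allows one function to change from
region to region.

\begin{proposition}\label{prop:end}
Let $N,\theta\ge1$, and let $\mathcal S$ be an $N$-Carleson family of regions
contained in a region $S$. For $S'\in\mathcal S$, let $b_{S'}$ be supported in
$Q_{S'}$, with $|b_{S'}|\le1$ and $[b_{S'}]_{S'}\le\theta/N$. Fix $i$, and let
$f_j$, $j\ne i$, be bounded by $1$ and supported in $Q_S$. Then, with $b_{S'}$ in
position $i$,
\[
\sum_{S'\in\mathcal S}|\Lambda_{S'}(f_1,\dots,b_{S'},\dots,f_{n+1})|\lesssim
\theta N^{-1/6}|Q_S|.
\]
\end{proposition}

\begin{proof}
Put $a_P=\langle b_{S'},\phi_P^i\rangle$ when $Q_P\in S'$. The regions with a cube
inside a given $R$ have their top inside $R$, with at most one exception. So Lemma
\ref{lem:size} gives $\size_i(a)^2\lesssim(\theta/N)^2(N+1)$. The other functions
have size $O(1)$.

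Let $\eta=N^{-1/6}$. By Lemma \ref{lem:decomp}, we can remove trees with
$\sum|R|\lesssim\eta^{-2}|Q_S|$ so that every $f_j$, $j\ne i$, has size at most
$\eta$ on the rest. By \eqref{eq:tree}, the removed trees contribute
$O(\theta N^{-1/2}\eta^{-2}|Q_S|)$.

For the rest, let $b=\sum\varepsilon_{S'}b_{S'}$ with independent random signs. Then
$|a_P|\le\E|\langle b,\phi_P^i\rangle|$ and
$\E\|b\|_2^2=\sum\|b_{S'}\|_2^2\le\theta|Q_S|$. By \eqref{eq:SE}, the contribution
is $O(\eta^{n-1}\theta^{1/2}|Q_S|)$.
\end{proof}

\section{Flat functions}\label{sec:flat}

In this section $D$ is larger than a constant depending on $n$, $d$ and the $B_j$.
For a finite set $\Theta\subset\R^d$ let
$\|x\|_\Theta=\max_{\theta\in\Theta}\dist(\theta\cdot x,\Z)$. Partitioning
$(\R/\Z)^\Theta$ into boxes and applying the pigeonhole principle gives
\begin{equation}\label{eq:bohr}
|\{x:|x|\le\ell,\ \|x\|_\Theta\le s\}|\ge\ell^d(s/2)^{|\Theta|},\qquad0<s\le1.
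\end{equation}

\begin{definition}
The class $\W_D$ consists of the functions $w:\R^d\to[e^{-D},1]$ for which there is
a set $\Theta$ with $|\Theta|\le D$ and $|w(x)-w(y)|\le e^D\|x-y\|_\Theta$ for all
$x,y$.
\end{definition}

These classes increase with $D$, contain the constant $1$, and are invariant under
translations and dilations. Moreover $\W_D\cdot\W_{D'}\subset\W_{D+D'}$.

\begin{definition}\label{def:flat}
Let $S$ be a region, and put $\omega^*(x)=\max_{x\in Q\in S}\av\omega Q$. A function
is \emph{$(D,\gamma)$-flat on $S$ with bound $A$} if it is a finite sum of functions
$f_a$ supported in $Q_S$, and there are positive multiples $\omega_a$ of elements of
$\W_D$ such that
\begin{itemize}
\item[(F1)] $|f_a|\le e^D\omega_a$;
\item[(F2)] $\int_Q|f_a|w\le\int_Q\omega_aw$ for all $Q\in S$ and
$w\in\W_{D^\gamma}$;
\item[(F3)] $\sum_a\omega_a^*\le A$ on $Q_S$.
\end{itemize}
\end{definition}

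For such a function $f$ we have $[f]_S\le A$. If $S'\subset S$ is a region, then
$f\one_{Q_{S'}}$ is flat on $S'$ with the same parameters. Our goal in this section
is the following estimate.

\begin{proposition}\label{prop:flat}
Let $f_1,\dots,f_n$ be $(D,20)$-flat on $S$ with bounds $A_1,\dots,A_n$, and let
$|f_{n+1}|\le1$. Then $|\Lambda_S(\vec f)|\lesssim D^CA_1\cdots A_n|Q_S|$, with
$C=C(n,d)$.
\end{proposition}

\subsection{Almost periods and sifting}

\begin{lemma}\label{lem:CS}
Let $\lambda\ge2$, let $a\le e^\lambda$ be a probability density on
$\mathbb T^d=\R^d/\Z^d$, let $|\varphi|\le1$, and put $\psi=\varphi*a*\tilde a$.
There is $\Theta\subset\Z^d$ with $|\Theta|\lesssim\lambda^4$ such that
$|\psi(t)-\psi(0)|\le\frac14$ whenever $\|t\|_\Theta\le e^{-C\lambda}$.
\end{lemma}

\begin{proof}
Let $k=\lceil3\lambda\rceil$ and $\eta=1/(100k)$. Draw $q$ independent points $x_i$
with density $a$, where $q\sim\lambda\eta^{-2}\sim\lambda^3$ with a large constant.
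By the Marcinkiewicz--Zygmund inequality,
$\|q^{-1}\sum_i\varphi(\cdot-x_i)-\varphi*a\|_\lambda\le\eta$ with probability at
least $\frac12$. The tuples with this property have Haar measure at least
$\frac12e^{-\lambda q}$. By Fubini's theorem there are a fixed tuple $(x_i)$ and a
set $X$ with $|X|\ge\frac12e^{-\lambda q}$ such that $(x_i+t)$ has the property for
all $t\in X$.

Translation by an element of $X-X$ therefore changes $\varphi*a$ by at most $2\eta$
in $L^\lambda$. Since $\|a\|_{\lambda'}\le e$, it changes $\psi$ by at most $2e\eta$
uniformly. With $\mu=\one_X/|X|$ and $\nu=(\mu*\tilde\mu)^{*k}$ we get
$\|\psi*\nu-\psi\|_\infty\le2ek\eta\le\frac1{16}$.

Let $\Delta=\{\xi:|\hat\mu(\xi)|\ge\frac12\}$. Let $\Theta\subset\Delta$ be maximal
among the subsets having no nontrivial relation with coefficients $0,\pm1$. Every
element of $\Delta$ is a combination of $\Theta$ with such coefficients. Choose
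$u_\theta(x)=\cos(2\pi\theta\cdot x+\beta_\theta)$ with $\int u_\theta\mu\ge\frac12$.
Jensen's inequality and the bound $e^{u/2}\le\cosh\frac12+u\sinh\frac12$ for
$|u|\le1$ give
\[
e^{|\Theta|/4}\le\int e^{\frac12\sum u_\theta}\mu\le
|X|^{-1}(\cosh\tfrac12)^{|\Theta|}\le|X|^{-1}e^{|\Theta|/8}.
\]
Hence $|\Theta|\lesssim\lambda^4$. Finally $\sum|\hat\psi|\le\|a\|_2^2\le e^\lambda$.
Separating the frequencies in $\Delta$ from the others, we obtain
\[
|\psi*\nu(t)-\psi*\nu(0)|\le
e^\lambda\big(2\pi|\Theta|\,\|t\|_\Theta+2\cdot4^{-k}\big)\le\tfrac18.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:inverse}
Let $Q$ be a cube, $v\in\W_D$ and $0\le g\le e^D$. If $\int_Qgw\le\int_Qvw$ for all
$w\in\W_{D^6}$, then $\|g\|_{U(Q)}\lesssim\|v\|_{U(Q)}$.
\end{proposition}

\begin{proof}
We may take $Q=[0,1)^d$, and we replace $g,v$ by $g\one_Q,v\one_Q$. Then
$\|g\|_1\le\|v\|_1\le1$. Put
\[
\eta=e^{-2nD},\qquad G=g*\tilde g,\qquad G_0=v*\tilde v,\qquad
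Z=\{G>8(G_0+2\eta)\}\subset[-1,1]^d.
\]
Note that $\eta\lesssim E(v)$.

\emph{Step 1.} We show that every probability density $a\le e^{(n+2)D}$ on $Q$
satisfies
\begin{equation}\label{eq:Z}
\int_Za*\tilde a\le\tfrac12.
\end{equation}
Apply Lemma \ref{lem:CS}, rescaled to $\R^d/8\Z^d$, to $\psi=\one_Z*a*\tilde a$. Let
$\Theta$ consist of the resulting frequencies, those of $v$, and the coordinate
vectors divided by $8$. Thus $|\Theta|\lesssim D^4$. Let $\kappa=e^{-CD}$ with $C$
large, and put
\[
b(t)=(1-\|t\|_\Theta/\kappa)_+,\qquad
b_0=b\one_{[-4,4]^d},\qquad\mu=b_0/\|b_0\|_1.
\]
The even density $\mu$ is supported in $|t|\le8\kappa$, and
$\|b_0\|_1\ge e^{-O(D^5)}$ by \eqref{eq:bohr}. For $s$ in the support of $\mu$ we
have $|\psi(-s)-\psi(0)|\le\frac14$ and
\begin{equation}\label{eq:G0}
\|G_0(\cdot-s)-G_0\|_\infty\le\|v(\cdot-s)-v\|_1\lesssim e^D\kappa,
\quad\text{so that}\quad\|G_0(\cdot-s)-G_0\|_\infty\le\eta/2.
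\end{equation}

For $x\in[-2,3]^d$, test the hypothesis with
$w(y)=\max(b(x-y),e^{-D^6})\in\W_{D^6}$. This gives $g*\mu\le v*\mu+\eta/4$ at $x$.
At all other points $g*\mu$ vanishes. The same inequality holds for $\tilde g$ and
$\tilde v$. Using both, and then \eqref{eq:G0},
\[
G*\mu\le v*\tilde g*\mu+\eta/4\le G_0*\mu+\eta/2\le G_0+\eta.
\]
If $t-s\in Z$ and $s$ is in the support of $\mu$, then $G(t-s)>8(G_0(t)+\eta)$. So
Chebyshev's inequality gives $\one_Z*\mu\le\frac18$ everywhere. Consequently
$\psi(0)\le\psi*\mu(0)+\frac14\le\frac38$, which proves \eqref{eq:Z}.

\emph{Step 2.} Let $h=g^{*(n-1)}$ and $H=h*\tilde h$. We have $0\le h\le e^D$ and
$\|H\|_1\le1$. A change of variables gives the sifting identity
\[
G(t)H(t)=\int_{|y|\le n}g_y*\tilde g_y(t)\,dy,\qquad g_y(x)=g(x)h(x+y).
\]
The values of $y$ with $\|g_y\|_1\le e^{-nD}$ contribute $O(\eta)$ to $\int GH$. For
the others, \eqref{eq:Z} applies to $g_y/\|g_y\|_1$. Hence
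$\int_ZGH\le\frac12\int GH+O(\eta)$, and
\[
E(g)=\int GH\le2\int_{Z^c}GH+O(\eta)\le16\int G_0H+O(\eta).
\]
By Plancherel's theorem and H\"older's inequality,
$\int G_0H\le E(v)^{1/n}E(g)^{1-1/n}$. Since $\eta\lesssim E(v)$, we conclude that
$E(g)\lesssim E(v)$.
\end{proof}

\subsection{Regular ranges of scales}

\begin{lemma}\label{lem:regular}
Let $|\Theta|\le nD$ and $\kappa=e^{-3D}$. There is a set of $O(D^5)$ exceptional
integers with the following property. If $[k_0,k_1]$ contains none of them and
$|y|\le3\cdot2^{k_1}$, there is $v\in\R^d$ with
\[
|v-y|\le\epsilon_12^{k_0},\qquad\|v\|_\Theta\le\kappa.
\]
\end{lemma}

We call such a point $v$ a \emph{period near $y$}.

\begin{proof}
Let $q=\lceil e^{7D}\rceil$ and
\[
\rho(y)=\prod_{\theta\in\Theta}\cos^{2q}(\pi\theta\cdot y)
=\sum_{\xi\in\Xi}c_\xi e(\xi\cdot y),\qquad
\Xi=\Big\{\sum_\theta j_\theta\theta:j_\theta\in\Z,\ |j_\theta|\le q\Big\}.
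\]
The coefficients are nonnegative with sum $1$, and
$c_0\ge(2q+1)^{-nD}\ge e^{-O(D^2)}$. Where $\|y\|_\Theta>\kappa$ we have
$\rho(y)\le\exp(-e^D)$.

For $\xi\ne0$ define $k(\xi)\in\Z$ by $2^{-k(\xi)}\le|\xi|<2^{1-k(\xi)}$. Suppose
that $\xi_1,\dots,\xi_p\in\Xi\setminus\{0\}$ satisfy $|\xi_{i+1}|\le|\xi_i|/4$.
Their subset sums are distinct, so $2^p\le(2pq+1)^{nD}$ and $p\lesssim D^2$. Thus
$k(\xi)$ takes $O(D^2)$ values on $\Xi$. Declare exceptional the integers within
$D^3$ of these values.

If $[k_0,k_1]$ contains no exceptional integer, each $\xi\in\Xi$ satisfies either
$|\xi|\le2^{1-k_1-D^3}$ or $|\xi|\ge2^{D^3-k_0}$. Average $\rho$ over the cube
$|v-y|\le\epsilon_12^{k_0}$. A frequency of the first kind contributes at least
$c_\xi/2$ to the real part. Those of the second kind contribute $O(2^{-D^3})$ in
total. The average therefore exceeds $\exp(-e^D)$, and the cube contains a suitable
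$v$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:flat}}
By multilinearity and (F3), we may assume that each $f_j$, $j\le n$, is a single
term satisfying (F1) and (F2) with $\omega_j\in\W_D$. We must then prove
\begin{equation}\label{eq:atoms}
|\Lambda_S(\vec f)|\lesssim D^C\int_{Q_S}\omega_1^*\cdots\omega_n^*.
\end{equation}
Put $\Omega_j(y)=\omega_j(B_j^{-1}y)$. There is a set $\Theta$ with $|\Theta|\le nD$
such that, for all $j\le n$,
\begin{equation}\label{eq:slow}
\Omega_j(y)\le2\Omega_j(y')\quad\text{whenever }\|y-y'\|_\Theta\le e^{-2D}.
\end{equation}

\emph{Step 1: reduction to one range of scales.} Apply Lemma \ref{lem:regular} to
$\Theta$. We use Lemma \ref{lem:tails} with $\vec s=(1,\dots,1,\infty)$. By (F2),
$\tau(Q)\le\inf_Q\prod\omega_j^*$ for $Q\in S$. So each exceptional scale
contributes $O(\int_{Q_S}\prod\omega_j^*)$.

The other scales of $S$ form $O(D^5)$ intervals $[k_0,k_1]$. The cubes of $S$ with
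scales in one such interval split into regions $S_R$, whose tops $R\in S$ have
sidelength $\ell_1=2^{k_1}$. By Lemma \ref{lem:tails} we may restrict all functions
to $R$. It now suffices to show, for functions so restricted, that
\begin{equation}\label{eq:oneR}
|\Lambda_{S_R}(\vec f)|\lesssim D^C|R|\prod_{j\le n}\av{\omega_j}R.
\end{equation}

\emph{Step 2: cutting along a Bohr set.} Let
$\mathcal B(s)=\{y:|y|\le\ell_1,\ \|y\|_\Theta\le s\}$, and write $E(Y)$ for
$E(\one_Y)$. Suppose that $\frac12e^{-2D}\le s\le e^{-2D}$. By \eqref{eq:bohr} and
the Cauchy--Schwarz inequality, the increasing function
$E(\mathcal B(s))/|R|^{2n-1}$ lies between $e^{-O(D^2)}$ and $O(1)$. This interval
of radii contains $\gtrsim e^D$ steps of length $3n\kappa$. We can therefore fix $s$
with $s+3n\kappa\le e^{-2D}$ and
\begin{equation}\label{eq:radius}
E(\mathcal B(s+3n\kappa))\le2E(\mathcal B(s)).
\end{equation}
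Let $\beta=\one_{\mathcal B(s)}$ and $\Psi=\beta^{*n}$. Define $\nu\ge e^{-O(D^2)}$
by $\|\Psi\|_2^2=E(\beta)=\nu^{2n}|R|^{2n-1}$. For $\vec x\in V$, the substitution
$y_j=B_jx_j-u_j$ shows that
\[
\int_{(\R^d)^n}\prod_{j\le n}\beta(B_jx_j-u_j)\,
\Psi\Big(B_{n+1}x_{n+1}+\sum_{j\le n}u_j\Big)du=\|\Psi\|_2^2.
\]
Inserting this in \eqref{eq:kernel} gives the exact identity
\begin{equation}\label{eq:identity}
\Lambda_{S_R}(\vec f)=\|\Psi\|_2^{-2}\int\Lambda_{S_R}(F_1^u,\dots,F_{n+1}^u)\,du,
\end{equation}
where $F_j^u(x)=f_j(x)\beta(B_jx-u_j)$ for $j\le n$, and
$F_{n+1}^u(x)=f_{n+1}(x)\Psi(B_{n+1}x+\sum u_j)$. We have
$\|F_{n+1}^u\|_2\lesssim\|\Psi\|_2$. Only those $u$ with $|u_j-B_jc_R|\le2\ell_1$
for all $j$ contribute.

\emph{Step 3: the pieces have small $U$ norms.} We claim that for these $u$,
\begin{equation}\label{eq:Ubound}
\|F_j^u\|_{U(Q)}\lesssim\nu\,\Omega_j(u_j),\qquad j\le n,\quad Q\in S_R.
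\end{equation}
Let $\ell=\ell(Q)$ and $Y=\{y\in B_jQ-u_j:\|y\|_\Theta\le s+\kappa\}$. We first
estimate $E(Y)$. It is the measure of the set of
$(y_1,\dots,y_{2n-1})\in Y^{2n-1}$ for which
$y_1+\dots+y_n-y_{n+1}-\dots-y_{2n-1}\in Y$.

Subtracting a period near $B_jc_Q-u_j$ translates $Y$ to a set $Y'$ on which
$|y|\le2\epsilon_0\ell$ and $\|y\|_\Theta\le s+2\kappa$. Choose a period near each
point of the lattice $10\epsilon_0\ell\,\Z^d$ in the cube $|y|\le\ell_1/(4n)$. These
periods form a set $X$ with $\#X\gtrsim|R|/|Q|$, and the sets $Y'+v$, $v\in X$, are
disjoint. Adding to $Y'$ any signed sum of at most $2n-1$ elements of $X$ gives a
subset of $\mathcal B(s+3n\kappa)$. Translating each of the $2n-1$ free variables by
an element of $X$, we find that
\[
(\#X)^{2n-1}E(Y)\le E(\mathcal B(s+3n\kappa)).
\]
By \eqref{eq:radius}, $E(Y)\lesssim\nu^{2n}|Q|^{2n-1}$.

Now define $w\in\W_{D^3}$ by
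\[
w(x)=\max\Big(e^{-D^3},\ \min\Big(1,\
\frac{s+\kappa-\|B_jx-u_j\|_\Theta}\kappa\Big)\Big).
\]
Then $|F_j^u|\le|f_j|w$ on $Q$. Since
$\W_{D^3}\cdot\W_{(2D^3)^6}\subset\W_{D^{20}}$, conditions (F1) and (F2) allow us to
apply Proposition \ref{prop:inverse}, with parameter $2D^3$, to $g=|f_j|w$ and
$v=\omega_jw$. By \eqref{eq:slow}, on $Q$ we have
$\omega_j(x)w(x)\le2\Omega_j(u_j)\one_Y(B_jx-u_j)+e^{-D^3}$. Thus
\[
\|F_j^u\|_{U(Q)}\lesssim\|\omega_jw\|_{U(Q)}\lesssim\nu\,\Omega_j(u_j)+e^{-D^3}.
\]
The last term is absorbed because $\nu\,\Omega_j\ge e^{-O(D^2)}$. This proves
\eqref{eq:Ubound}.

\emph{Step 4: summing the pieces.} Normalize $F_j^u$ by the right side of
\eqref{eq:Ubound}, and apply Proposition \ref{prop:U} with $H=e^{O(D^2)}$. By
\eqref{eq:identity},
\[
|\Lambda_{S_R}(\vec f)|\lesssim D^C\,\frac{\nu^n|R|^{1/2}}{\|\Psi\|_2}
\prod_{j\le n}\int_{|u_j-B_jc_R|\le2\ell_1}\Omega_j(u_j)\,du_j.
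\]
The fraction equals $|R|^{1-n}$; the density of the Bohr set has cancelled. By Lemma
\ref{lem:regular} and the choice of $\epsilon_1$, the domain of the $j$th integral
is covered by $O(1)$ translates of $B_jR$ by periods. By \eqref{eq:slow}, that
integral is $O(|R|\av{\omega_j}R)$. This proves \eqref{eq:oneR}, hence
\eqref{eq:atoms}. \qed

\section{The local estimate}\label{sec:local}

\begin{theorem}\label{thm:local}
Let $\alpha_j\ge0$ have sum $1$, and let $\epsilon>0$. If $S$ is a region and the
$f_j$ are supported in $Q_S$ and bounded by $1$, then
\[
|\Lambda_S(\vec f)|\lesssim_\epsilon
\prod_{j=1}^{n+1}[f_j]_S^{\,1-\alpha_j-\epsilon}\,|Q_S|.
\]
\end{theorem}

\subsection{A stopping time}
The next lemma splits a region into about $M$ layers. On each layer the function is
flat, up to a remainder whose averages are about $M$ times smaller.

\begin{lemma}\label{lem:stop}
Let $r\ge1$ be an integer, $\gamma,M\ge2$, $D\ge\max(2,r\log M)$ and
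$D_j=D^{(\gamma+1)^j}$. Let $S$ be a region and let $|f|\le\one_{Q_S}$ satisfy
$[f]_S\le\delta$, where $\delta\ge M^{-r}$. Then $S$ has a partition into a
$C_rM$-Carleson family of regions $S'$, and for each of them
\[
f\one_{Q_{S'}}=b_{S'}+\sum_{j=0}^rg_{S'}^j.
\]
All these functions are supported in $Q_{S'}$ and bounded by $1$. Moreover
$[b_{S'}]_{S'}\le2^d\delta/M$, and $g^j_{S'}$ is $(D_j,\gamma)$-flat on $S'$ with
bound $C_rD_rM\delta$.
\end{lemma}

\begin{proof}
We may assume $f\ge0$, and restore its argument at the end.

\emph{Step 1: atoms.} An atom $a$ of class $j$ consists of a birth cube $Q_a\in S$,
a positive multiple $\omega_a$ of an element of $\W_{D_j}$, and a function $f_a\ge0$
supported in $Q_a$. Only $f_a$ changes during the construction, and it decreases. At
all times,
\begin{equation}\label{eq:invariant}
\sum_af_a=f,\qquad f_a\le M^{-j}\delta^{-1}\omega_a\quad\text{in class }j.
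\end{equation}
Start with one atom of class $0$, with $Q_a=Q_S$, $\omega_a=\delta$ and $f_a=f$.
Visit the cubes $Q\in S$ in order of decreasing size. Suppose that some atom of
class $j$ with $Q_a\supset Q$, and some $w\in\W_{D_j^\gamma}$, satisfy
\begin{equation}\label{eq:violate}
\int_Qf_aw>M\int_Q\omega_aw.
\end{equation}
Then create an atom $a'$ of class $j+1$, with
\[
Q_{a'}=Q,\qquad\omega_{a'}=M\omega_aw,\qquad f_{a'}=f_aw\one_Q,
\]
and subtract $f_{a'}$ from $f_a$. This preserves \eqref{eq:invariant}. Repeat until
\eqref{eq:violate} fails for all atoms and all $w$, and then pass to the next cube.
The process is finite. Indeed, each step multiplies $f_a$ on $Q$ by at most
$1-e^{-D_j^\gamma}$, and atoms of class $r$ never satisfy \eqref{eq:violate}.

In each class, the values of the functions $f_a$ at birth add up to at most $f$. Let
$e_Q$ be the sum of these values over the atoms of positive class born at $Q$. By
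\eqref{eq:violate}, such an atom has $\int_{Q_a}\omega_a\le\int f_a$ at birth. Hence
\begin{equation}\label{eq:mass}
\sum_Qe_Q\le rf,\qquad\sum_a\int_{Q_a}\omega_a\le(r+1)\delta|Q_S|.
\end{equation}

\emph{Step 2: control of the weights.} The supremum of $\omega_a$ is at most
$e^{D_r}\av{\omega_a}{Q_a}$. By the weak $(1,1)$ inequality, its dyadic maximal
function on $Q_a$ has integral at most $(1+D_r)\int_{Q_a}\omega_a$. Put
\[
W(Q)=\sum_{a:\,Q_a\supset Q}\ \max_{Q\subset Q'\subset Q_a}\av{\omega_a}{Q'},\qquad
A=2(1+D_r)(r+1)\delta.
\]
The quantity $W(Q)$ increases as $Q$ shrinks. By \eqref{eq:mass}, the maximal cubes
of $S$ with $W(Q)>A$ have total measure at most $|Q_S|/2$. The cubes with $W(Q)\le A$
form a region $S^0$ with top $Q_S$. Inside each of the maximal cubes just discarded,
restart the whole construction from Step 1. The resulting regions $S^0$ partition
$S$ and form a $2$-Carleson family. It is thus enough to partition the first $S^0$.

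\emph{Step 3: layers.} Declare $Q_S$ a stopping cube. The stopping children of a
stopping cube $R$ are the maximal cubes $Q\in S^0$ with $Q\subsetneq R$ and
\begin{equation}\label{eq:stoprule}
\Big\langle\sum_{Q\subset Q'\subsetneq R}e_{Q'}\Big\rangle_Q>\frac\delta M.
\end{equation}
Let $S_R$ consist of the cubes of $S^0$ inside $R$ which lie in no stopping child of
$R$. For different stopping cubes containing a given point, the sums in
\eqref{eq:stoprule} involve disjoint sets of cubes $Q'$. So, for $X\in S^0$, the
stopping cubes in $X$ other than $Q_S$ have total measure at most
$\frac M\delta\int_Xrf\le rM|X|$. The regions $S_R$ are therefore
$(1+rM)$-Carleson.

For $x\in R$, let $Q(x)$ be the smallest cube of $S_R$ containing $x$. For an atom
with $Q_a\supset R$, let $g_a(x)$ be the value of $f_a(x)$ when the visit to $Q(x)$
ends. Set $g_a=0$ outside $R$. Let $g^j_{S_R}$ be the sum of these $g_a$ in class
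$j$. On each $Q\in S_R$, the function $g_a$ is at most the value of $f_a$ at the end
of the visit to $Q$. Hence (F2) holds with the weights $M\omega_a$. Condition (F1)
follows from \eqref{eq:invariant}, since $\delta^{-1}\le e^D$. Condition (F3) holds
with bound $MA$, since $S_R\subset S^0$.

The remainder $b_{S_R}=f\one_R-\sum_jg^j_{S_R}$ comes from atoms born strictly
inside $R$. On a leaf $I$ of $S_R$ it satisfies
\[
0\le b_{S_R}\le\sum_{I^{(1)}\subset Q'\subsetneq R}e_{Q'}.
\]
The parent $I^{(1)}$ belongs to $S_R$, so it fails \eqref{eq:stoprule}. Thus
$\av{b_{S_R}}I\le2^d\delta/M$. Every cube of $S_R$ is a union of leaves, and the
proof is complete.
\end{proof}

\subsection{The induction}
We remove the flatness assumption from one function at a time. For $0\le i\le n$,
consider the following statement.

\medskip\noindent
$\mathcal P(i)$: \emph{For every integer $L\ge1$ there are $\gamma\ge2$ and $C$ with
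the following property. Let $M\ge2^d$, $D\ge C\log M$ and
$A_1,\dots,A_n\ge M^{-L}$. Let $S$ be a region, and let $|f_j|\le\one_{Q_S}$ for all
$j$. Suppose that $f_j$ is $(D,\gamma)$-flat on $S$ with bound $A_j$ for $j\le i$,
and that $[f_j]_S\le A_j$ for $i<j\le n$. Then}
\[
|\Lambda_S(\vec f)|\le CM^{2(n-i)}D^CA_1\cdots A_n|Q_S|.
\]

\begin{proof}[Proof of Theorem \ref{thm:local}]
Proposition \ref{prop:flat} gives $\mathcal P(n)$. Let $i\ge1$ and assume
$\mathcal P(i)$. We prove $\mathcal P(i-1)$ for a given $L$; the constants below may
depend on $L$. Put $L'=6nL$ and $r=2L'$. Let $\gamma'$ be the exponent supplied by
$\mathcal P(i)$ with $r$ in place of $L$, and set
\[
\gamma=(\gamma'+1)^{r+1},\qquad D_j=D^{(\gamma'+1)^j}.
\]
Then $f_1,\dots,f_{i-1}$ are $(D_j,\gamma')$-flat for every $0\le j\le r$. We may
assume $A_i\le1$. Write $A'=\prod_{j\le n,\,j\ne i}A_j$, and let $\Lambda_{S'}[b]$
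denote $\Lambda_{S'}(\vec f)$ with $f_i$ replaced by $b$.

For $0\le l\le L'$ put $\delta_l=A_i(2^d/M)^l\ge M^{-r}$. We construct partitions
$\mathcal S_l$ of $S$ into regions $S'$, with functions
$|b_{S'}|\le\one_{Q_{S'}}$ such that $[b_{S'}]_{S'}\le\delta_l$. Begin with
$\mathcal S_0=\{S\}$ and $b_S=f_i$. To obtain $\mathcal S_{l+1}$ and its functions,
apply Lemma \ref{lem:stop}, with parameters $r,\gamma',M,D,\delta_l$, to each pair
$(S',b_{S'})$ of level $l$. The family $\mathcal S_l$ is $(C'M)^l$-Carleson, with
$C'=C'(r)\ge1$.

Let $S''\in\mathcal S_{l+1}$ be part of $S'\in\mathcal S_l$. By Lemma
\ref{lem:tails}, restricting all functions in $\Lambda_{S''}[b_{S'}]$ to $Q_{S''}$
costs $O(\delta_lA'|Q_{S''}|)$. The $i$th function then becomes
$b_{S''}+\sum_jg^j_{S''}$. Statement $\mathcal P(i)$, with $D_j$ in place of $D$,
applies to the term containing $g^j_{S''}$. In the term containing $b_{S''}$, we
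undo the restriction of the other functions at the same cost as before. Thus
\[
\big|\Lambda_{S''}[b_{S'}]-\Lambda_{S''}[b_{S''}]\big|\lesssim
M^{2(n-i)}D^{C}\,M\delta_l\,A'\,|Q_{S''}|.
\]
The tops of level $l+1$ have total measure $O(M^{l+1}|Q_S|)$, and
$\delta_lM^l\lesssim A_i$. Summing over these regions and over $l<L'$, we get
\[
|\Lambda_S(\vec f)|\lesssim M^{2(n-i)+2}D^CA_iA'|Q_S|
+\sum_{S'\in\mathcal S_{L'}}|\Lambda_{S'}[b_{S'}]|.
\]
Apply Proposition \ref{prop:end} with $N=(C'M)^{L'}$ and $\theta=(2^dC')^{L'}$. The
last sum is at most a constant times
$M^{-L'/6}|Q_S|=M^{-nL}|Q_S|\le A_iA'|Q_S|$. This proves $\mathcal P(i-1)$.

Finally, let $A_j=[f_j]_S$ and $\delta=A_1\cdots A_n$, which we may assume positive.
Use $\mathcal P(0)$ with $M=2^d\delta^{-1/L}$ and $D=C\log M$. It gives
\[
|\Lambda_S(\vec f)|\lesssim_LM^{2n+1}\delta|Q_S|\lesssim_L
\delta^{1-(2n+1)/L}|Q_S|.
\]
Take $L$ large. By symmetry,
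$|\Lambda_S(\vec f)|\lesssim_\epsilon\prod_{j\ne i}[f_j]_S^{1-\epsilon}|Q_S|$ for
every $i$. The geometric mean of these bounds with weights $\alpha_i$ gives the
theorem.
\end{proof}

\section{The mixed-norm, multiple vector-valued estimate}\label{sec:mixed}

\begin{proof}[Proof of Theorem \ref{thm:sparse}]
Choose $\alpha_j>0$ with sum $1$, and $\epsilon>0$, so that
$1/s_j<1-\alpha_j-\epsilon$. Let the $f_j$ be bounded and supported in the top of a
region $S$, with $\av{f_j}{s_j,Q}\le1$ for all $Q\in S$. Splitting according to
level sets, write $f_j=\sum_{i\ge0}2^if_{j,i}$ with $|f_{j,i}|\le1$ and
$[f_{j,i}]_S\lesssim2^{-is_j}$. Theorem \ref{thm:local} yields a convergent
geometric series. By homogeneity, for all bounded functions supported in $Q_S$,
\begin{equation}\label{eq:locals}
|\Lambda_S(\vec f)|\lesssim|Q_S|\prod_j\max_{Q\in S}\av{f_j}{s_j,Q}.
\end{equation}

Now let the $f_j$ be Schwartz functions. The ancestors of a good cube exhaust
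$\R^d$, so all active cubes lie in one region $S$. Starting from $R=Q_S$, stop at
the maximal cubes $Q\in S$ inside $R$ for which
$\av{f_j}{s_j,Q}>2(n+1)\av{f_j}{s_j,R}$ for some $j$, and iterate. The stopping
children of $R$ cover at most half of $R$. So the stopping cubes have pairwise
disjoint subsets of at least half their measure. Let $S_R$ be the corresponding
regions. Lemma \ref{lem:tails} and \eqref{eq:locals} give
\[
|\Lambda_S(\vec f)|\le\sum_R|\Lambda_{S_R}(\vec f)|\lesssim
\sum_R|R|\inf_R\mathcal M_{\vec s}(\vec f)\lesssim\int\mathcal M_{\vec s}(\vec f).
\]
This is uniform in the grid and in the set of active cubes. Summing over the $J$
residue classes and using \eqref{eq:random} proves the theorem for Schwartz
functions.

After decreasing the $s_j$ if necessary, there is a H\"older tuple with
$s_j<p_j<\infty$. The right side of the inequality is bounded and continuous on
$\prod L^{p_j}$. Hence $T$, and the inequality, extend to these spaces.
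\end{proof}

To pass to mixed norms we use extrapolation, in the manner of \cite{Ni,LMMOV}. Fix
$s_1,\dots,s_{n+1}\in(1,\infty)$, and call a H\"older tuple \emph{admissible} if
$1/p_j<1/s_j$ for all $j$. For weights $w_1,\dots,w_n$ on a Euclidean space put
$w=w_1\cdots w_n$, $w_{n+1}=w^{-1}$ and
\[
[\vec w]_{\vec p}=\sup_Q\prod_{j=1}^{n+1}\av{w_j^{-1}}{t_j,Q},\qquad
\frac1{t_j}=\frac1{s_j}-\frac1{p_j}.
\]
Only weights with $[\vec w]_{\vec p}<\infty$ are considered, and $\Phi$ denotes an
increasing function.

\begin{theorem}[Nieraeth \cite{Ni}; see also \cite{LMMOV}]\label{thm:extrap}
\leavevmode
\begin{itemize}
\item[(i)] If $\vec p$ is admissible and $1<p_j<\infty$ for all $j$, then
\[
\int\mathcal M_{\vec s}(\vec f)\le\Phi([\vec w]_{\vec p})
\prod_{j\le n+1}\|f_jw_j\|_{p_j}.
\]
\item[(ii)] Let $F,F_1,\dots,F_n$ be measurable. Suppose that
\begin{equation}\label{eq:weighted}
\|Fw\|_{p_{n+1}'}\le\Phi([\vec w]_{\vec p})\prod_{j\le n}\|F_jw_j\|_{p_j}
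\end{equation}
holds for one admissible tuple and all weights. Then it holds for every admissible
tuple and all weights, with a new $\Phi$ depending only on the old one, the
exponents and the dimension. Infinite exponents are allowed in both tuples.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $s_j$ with $\max(u_j,0)<1/s_j<1-\alpha_j$. Then $1<\sum1/s_j<n$, and all the
H\"older tuples in the statement are admissible. By Theorem \ref{thm:sparse},
Theorem \ref{thm:extrap} and duality, \eqref{eq:weighted} holds on $\R^d$ for
$F=T(f_1,\dots,f_n)$, $F_j=f_j$ and every admissible tuple.

List all variables as $z_1,\dots,z_N$, from the outermost norm to the innermost.
Each is a spatial coordinate or a parameter, that is, a variable of $\mathcal X$.
Let $F^l$ and $F_j^l$ be obtained from $T(f_1,\dots,f_n)$ and $f_j$ by taking the
prescribed norms in $z_{l+1},\dots,z_N$. We claim that they satisfy
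\eqref{eq:weighted} for every admissible tuple, as functions of the spatial
coordinates among $z_1,\dots,z_l$, uniformly in the parameters among
$z_1,\dots,z_l$. If there are no such coordinates, this is read as an inequality
between numbers.

We have just proved the claim for $l=N$. Assume it for some $l\ge1$, and use it with
the tuple $\vec p$ attached to $z_l$. If $z_l$ is a parameter, take the
$L^{p_{n+1}'}$ norm in $z_l$ and apply H\"older's inequality. If $z_l$ is a spatial
coordinate, use weights independent of it; adding such a variable does not change
$[\vec w]_{\vec p}$. In both cases Fubini's theorem gives \eqref{eq:weighted} for
$F^{l-1},F_j^{l-1}$ and the tuple $\vec p$. Theorem \ref{thm:extrap}(ii) extends it
to all admissible tuples. The case $l=0$ is the theorem.
\end{proof}

Corollary \ref{cor:BHT} is the case in which all components are equal and there are
no parameters.

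\section{Applications and limits of the range}\label{sec:app}

Condition \eqref{eq:range} becomes simple for bilinear operators and two exponents.

\begin{corollary}\label{cor:two}
Let $T$ be a bilinear kernel operator of rank one. Let $(p_1,p_2,p_3)$ and
$(r_1,r_2,r_3)$ be H\"older tuples, and put $p=p_3'$ and $r=r_3'$. If
$|\frac1p-\frac1r|<1$, then
\begin{equation}\label{eq:two}
T:L^{p_1}L^{r_1}\times L^{p_2}L^{r_2}\to L^pL^r.
\end{equation}
The inner norm may be taken in a parameter or in some of the spatial variables. In
particular, \eqref{eq:two} holds for all H\"older tuples with $1\le p,r<\infty$.
\end{corollary}

\begin{proof}
Each term in \eqref{eq:range} is $1/p_j$, $1/r_j$ or $0$. If some term is $0$, the
sum is less than $2$. Otherwise the sum is $1$ or $1\pm(1/p_j-1/r_j)$ for some $j$.
This is less than $2$: automatically for $j=1,2$, and by hypothesis for $j=3$.
\end{proof}

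\begin{proposition}\label{prop:counter}
On $\R^2$, let $T(f,g)(x)=\mathrm{p.v.}\int f(x+t)g(x-t)K(t)\,dt$, where $K$ is the
Riesz kernel $t_1(t_1^2+t_2^2)^{-3/2}$. If \eqref{eq:two} holds with the outer norm
in $x_1$ and the inner norm in $x_2$, then $\frac1r-\frac1p\le1$.
\end{proposition}

\begin{proof}
For $0\le i<N$ let $I_i=[1+\frac iN,1+\frac{i+1}N)$, and put
\[
f(x)=\sum_i\one_{I_i}(x_1)\one_{[i,i+1)}(x_2),\qquad g(x)=f(-x_1,x_2).
\]
All mixed norms of $f$ and $g$ equal $1$. For $|x_1|\le1/(8N)$ the integrand
defining $T(f,g)(x)$ is nonnegative. Suppose also that
$x_2\in(i+\frac14,i+\frac34)$. Then the integrand is $\gtrsim1$ when $t_1$ is in the
middle half of $I_i$ and $|t_2|\le\frac14$. So $T(f,g)(x)\gtrsim1/N$ at these
points, and $\|T(f,g)\|_{L^pL^r}\gtrsim N^{-1-1/p+1/r}$. Let $N\to\infty$.
\end{proof}

The necessary condition reads $1/r_1+1/r_2+1/p_3\le2$. Thus the constant in
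\eqref{eq:range} cannot be increased for $n=2$. Consider also the two tuples with
reciprocals
\[
\Big(\frac1{p_j}\Big)=\Big(\frac1{10},\frac1{10},\frac45\Big),\qquad
\Big(\frac1{r_j}\Big)=\Big(\frac7{10},\frac7{10},-\frac25\Big).
\]
Each lies separately in the range of Theorem \ref{thm:BM}, yet \eqref{eq:two} fails.
So the parameters $\alpha_j$ cannot be chosen independently for the different
components, which answers the question raised after the main theorem of \cite{BM}.
We do not decide \eqref{eq:two} when $\frac1r-\frac1p=1$ or when
$\frac1p-\frac1r\ge1$.

\end{document}
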